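\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newcommand{\PATH}{\mathrm{PATH}}
\newcommand{\RECT}{\mathrm{RECT}}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}

\title{\bf Breaking the $n^{3/2}$ Barrier in Quantum Query Lower Bounds\\ for Graph Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The quantum query complexity of the diameter of an $n$-vertex graph has remained unknown. The best lower bound, $\Omega(n^{3/2})$, already holds for single-source shortest paths, and Grover search over the sources costs as much as reading the whole adjacency matrix. \citet{WB} asked whether the diameter is harder than a single eccentricity, and left this gap as an open problem.

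\medskip\noindent We prove that the diameter requires $n^{7/4-o(1)}$ quantum queries to the adjacency matrix, even in undirected unweighted graphs of polylogarithmic diameter. In the adjacency list model with $m$ edges of weight $1$ or $2$, we prove the lower bound $n^{-o(1)}\min\{m,n^{3/4}\sqrt m\}$. In particular, there is no polynomial saving over reading the input when $m\le n^{3/2}$. The hard graph has about $\sqrt n$ hubs. Pairs of hubs are joined by shallow networks that are hard to traverse, and about $n^2$ vertex pairs share these networks.

\medskip\noindent We also give a short algorithm, based on $\sqrt n$ random hubs, that makes $\tilde O(n^{7/4})$ matrix queries on unweighted graphs. Hence the exponent $7/4$ is exact.
\end{abstract}

\section{Introduction}

Quantum search gives polynomial speedups for many graph problems, and query complexity is the setting in which such speedups can be proved optimal. \citet{DHHM} determined the query complexity of connectivity, minimum spanning trees and single-source shortest paths up to logarithmic factors. On dense graphs the answer is $n^{3/2}$ in each case. The diameter is the natural next problem. It is a single number, but it depends on all pairwise distances, and the $n$ single-source computations behind it all read the same input. The question is how much of their work a quantum algorithm can share.

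\medskip\noindent\textbf{Graph access models.}
In the \emph{adjacency matrix model}, a query asks whether two vertices are adjacent. In the \emph{adjacency list model}, the degrees are known, and a query returns the $j$th neighbor of a vertex together with the weight of that edge. We mostly work in a third model, the \emph{host model}. Here a host graph with $n$ vertices and at most $m$ edges is public, the input is a spanning subgraph, and a query asks whether a host edge is present. The matrix model is the case of a complete host. Our lower bound also holds if absent edges are kept with weight $2$, and in this form it applies to adjacency lists.

\subsection{Open Problem and Known Bounds}

A graph has finite diameter exactly when it is connected, so the diameter needs $\Omega(n^{3/2})$ matrix queries \citep{DHHM}. For weighted graphs in the list model, \citet{WB} proved the lower bound $\Omega(\sqrt{nm})$, which is also the complexity of one eccentricity. They gave an algorithm with running time $\tilde O(n\sqrt m)$, which never makes fewer queries than the trivial $O(m)$. They suggested that the diameter should be harder than one eccentricity, and named the gap between the two bounds as a major open problem.

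More is known in a special case. \citet{GLZ} showed that deciding whether the diameter is at most two takes between $\Omega(n^{5/4})$ and $\tilde O(n^{17/12})$ matrix queries. So this case cannot give a lower bound above $n^{3/2}$, and we know of no such bound in either model.

\subsection{Our Results and Techniques}

\noindent\textbf{Breaking the $n^{3/2}$ barrier.}
Our main result (Theorem~\ref{thm:main}) is that for every $\varepsilon>0$ and every density, the diameter needs
\[
\Omega\big(n^{-\varepsilon}\min\{m,\;n^{3/4}\sqrt m\}\big)
\]
quantum queries, both in the host model and in the weighted list model. This is polynomially larger than $\sqrt{nm}$ whenever $m\ge n^{1+\Omega(1)}$. In the matrix model it gives $n^{7/4-o(1)}$.

The exponent is the product of three factors, $n\cdot n^{1/2}\cdot n^{1/4}$. The first is the cost of searching the $n^2$ vertex pairs for one that is too far apart. We show that this search stays hard when the pairs share a pool of only $n$ hub-to-hub connections. The second is the cost of testing one connection, which is a shallow network with $\sqrt n$ switches. The third is the cost of reading one switch, which is hidden among $\sqrt n$ entries of the matrix.

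\medskip\noindent\textbf{A matching algorithm.}
Breadth-first searches from $\sqrt n$ random hubs make most of the probes of a typical further search unnecessary. This gives $\tilde O(n^{3/4}\sqrt m)$ queries in the host model (Theorem~\ref{thm:upper}). The argument combines standard tools, and its purpose is to show that the lower bound is tight.

\subsection{Further Related Work}

\begin{itemize}
\item \textbf{Quantum graph algorithms.} \citet{CGP} detect directed paths of any constant length with polynomially fewer than $n^{3/2}$ queries. \citet{Goyal} gives a subquadratic query algorithm for minimum weight cycles in undirected graphs. Random hubs are a classical tool \citep{UY}. Learning a sample before a quantum search is the method of \citet{CKK} and \citet{BKT19} for circuits with shared inputs.

\item \textbf{Polynomial lower bounds.} Section~\ref{sec:network} follows the plan of \citet{BT} and \citet{Sherstov}, who repeatedly compose with a sparse dual witness for OR. We use the language of bounded indistinguishability \citep{BIVW}. What we add is a step that preserves the form of a shallow network and increases its width only about as much as its complexity.

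\item \textbf{Planted certificates.} Section~\ref{sec:rect} weights Fourier coefficients as in the dual learning graphs of \citet{BR}, and conditions on a planted certificate as in \citet{Belovs} and \citet{GZ}. We add a Lipschitz version of the closure of a set in an expander \citep{AR}, and apply it once to rows and once to columns.

\item \textbf{Unique shortest paths.} Our routes are straight lines whose directions lie on a sphere. This idea goes back to \citet{Behrend}, and was used for layered graphs by \citet{Hesse} and \citet{AB}.
\end{itemize}

\section{Background}

We write $[N]=\{1,\dots,N\}$. The notation $\tilde O$ hides polylogarithmic factors. Other hidden constants may depend on the fixed parameters $\varepsilon$ and $\theta$.

\subsection{Quantum Query Complexity}

An algorithm with input $z\in\{0,1\}^I$ alternates input-independent unitaries with queries. A query applies the phase $(-1)^{z_i}$ when the query register holds $i\in I$, and does nothing when it holds a null value. We write $Q(F)$ for the number of queries needed to compute $F$ with error $1/3$. Repeating $O(\log(1/\eta))$ times reduces the error to $\eta$.

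\begin{lemma}[\citealp{BBCMW}]\label{lem:poly}
The acceptance probability of a $T$-query algorithm is a polynomial of degree at most $2T$ in the input bits.
\end{lemma}

Let $\Gamma$ be a real matrix with rows indexed by $F^{-1}(0)$ and columns by $F^{-1}(1)$. Let $\Gamma_i$ be obtained from $\Gamma$ by setting to zero the entries $(z,z')$ with $z_i=z'_i$. The adversary bound $\Adv(F)$ is the maximum of $\|\Gamma\|$ subject to $\|\Gamma_i\|\le1$ for all $i$.

\begin{lemma}[\citealp{HLS,Reichardt}]\label{lem:adv}
For Boolean functions $F$ and $g$, we have $Q(F)=\Theta(\Adv(F))$. Also $Q(F\circ g)=\Omega(Q(F)Q(g))$, where the copies of $g$ have disjoint inputs.
\end{lemma}

\subsection{A Basic Probability Fact}

The next lemma is a form of the dual polynomial for OR \citep{Spalek,BKT18}. We include a proof because we need the sparsity in (iii).

\begin{lemma}\label{lem:or}
Let $b\ge1$ be an integer and let $Z$ be a set of size $64b^2$. There are distributions $\mu_0,\mu_1$ on subsets $X\subseteq Z$ such that:
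\begin{enumerate}[(i)]
\item any $b$ membership bits of $X$ have the same joint law under $\mu_0$ and $\mu_1$;
\item $X$ is never empty under $\mu_1$, and is empty with probability at least $3/4$ under $\mu_0$;
\item under both distributions, each element lies in $X$ with probability at most $10/|Z|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S=\{1,32\}\cup\{64i^2:i\in[b]\}$ and $\lambda_t=\prod_{t'\in S\setminus\{t\}}t'/(t'-t)$. By Lagrange interpolation, $P(0)=\sum_{t\in S}\lambda_tP(t)$ for every polynomial $P$ of degree at most $b$. Clearly $\lambda_1>0$. Since
$\prod_{j\in[b]\setminus\{i\}}\frac{j^2}{|j^2-i^2|}=\frac{2(b!)^2}{(b-i)!(b+i)!}\le2$, we have
\[
|\lambda_{64i^2}|\le\frac{2}{(64i^2-1)(2i^2-1)}\le\frac2{63i^4},
\qquad
|\lambda_{32}|=\frac1{31}\prod_{j\in[b]}\Big(1-\frac1{2j^2}\Big)^{-1}\le\frac1{31(1-\pi^2/12)}<0.182 .
\]
Hence $\sum_{t\ne1}|\lambda_t|<1/3$ and $\sum_{t\ne1}t|\lambda_t|<10$.

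Let $\omega_0$ put mass $1$ on $0$ and mass $|\lambda_t|$ on each $t$ with $\lambda_t<0$. Let $\omega_1$ put mass $\lambda_t$ on each $t$ with $\lambda_t>0$. These measures have equal moments of orders $0,\dots,b$, and their common total mass lies in $[1,4/3]$. Normalize them, and let $\mu_y$ choose a size $t$ from $\omega_y$ and then a uniform $t$-subset of $Z$. The probability that $j$ given elements all lie in a uniform $t$-subset is a polynomial of degree $j$ in $t$, which gives (i). Part (ii) is immediate. The common mean size is less than $10$, which gives (iii).
\end{proof}

\section{Lower Bound for the Diameter}

The construction composes two Boolean functions, which we define first. A path in a layered graph is \emph{monotone} if every step goes to the next layer.

\begin{definition}[Network]
A network is a directed graph with layers $V_1,\dots,V_h$, in which every arc goes from one layer to the next. Its \emph{depth} is $h$, its \emph{width} is $\max_i|V_i|$, and its \emph{load} is the largest number of arcs between two consecutive layers. Every vertex is a switch, and a \emph{setting} $z$ turns each vertex on ($1$) or off ($0$). A path is \emph{live} if all its vertices are on. We let $\PATH(z)=1$ if there is a live path from $V_1$ to $V_h$, and $\PATH(z)=0$ otherwise.
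\end{definition}

\begin{definition}[Opaque network]
A network is $(d,\gamma)$-opaque if there are distributions $\nu_0,\nu_1$ on its settings that have the same marginal on every set of fewer than $d$ vertices, and satisfy $\Pr_{\nu_y}[\PATH=y]\ge1-\gamma$ for $y=0,1$.
\end{definition}

\begin{definition}[Rectangle function]
Let $R=[w]\times[r]$ and $U=[r^2]$. Given maps $a_1,\dots,a_w:U\to[r]$, put $A_u=\{(i,a_i(u)):i\in[w]\}\subseteq R$. For $\cT\subseteq U\times U$ and $x\in\{0,1\}^{R\times R}$, we let $\RECT_\cT(x)=1$ if, for every $(u,v)\in\cT$, the rectangle $A_u\times A_v$ contains a cell where $x$ is $1$. Otherwise $\RECT_\cT(x)=0$.
\end{definition}

\subsection{Challenges and the New Construction}

Suppose that each pair of hubs is joined by its own gadget on $s$ vertices. A matrix with $n^2$ entries has room for about $(n/s)^2$ such gadgets. Testing one costs at most about $s^{3/2}$ queries, so searching for a broken one costs about $(n/s)s^{3/2}\le n^{3/2}$. To go beyond this, the $n^2$ vertex pairs must share the gadgets without making the search easier.

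There is a second difficulty. The usual hard instances for connectivity are long paths in an unknown order. When many gadgets of this kind share vertices, they create shortcuts for each other. We need gadgets that are equally hard, but have few layers in a public order.

For dense graphs, with $r\approx s\approx\sqrt n$, the proof has four steps.
\begin{enumerate}[1)]
\item Build a network of width $s$ and polylogarithmic depth with $Q(\PATH)\approx s$.
\item Show that hiding each switch among $s$ possible edges multiplies the complexity by $\sqrt s$.
\item Show that $\RECT$ can need about $r^2$ queries, although it has only $O(r^2)$ variables.
\item Place one network on the route between each pair of hubs, so that the diameter computes $\RECT\circ\PATH$.
\end{enumerate}

\subsection{Shallow Networks with Nearly Linear Complexity}\label{sec:network}

In this subsection $f$ is a sufficiently large power of two, and
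\[
\kappa=(\log_2f)^2,\qquad \sigma=\lfloor f/(20\kappa)\rfloor,\qquad M=\sigma f^2 .
\]
Thus $f^3/(40\kappa)\le M\le f^3$. The basic component is a \emph{bank}. It transmits $M$ bits with about $f$ vertices per bit, and no $f/8$ of its vertices reveal anything about these bits.

\begin{lemma}[Bank]\label{lem:bank}
There is a network of depth $4\kappa+1$, width at most $\kappa f^4$ and load at most $\kappa Mf^2$, whose first and last layers consist of one entry and one exit for each of $M$ channels. For each $y\in\{0,1\}^M$ there is a distribution on its settings such that:
\begin{enumerate}[(a)]
\item there is never a live path from the entry of one channel to the exit of another;
\item for each channel $e$, with probability at least $1-2^{-\kappa}$, there is a live path from entry $e$ to exit $e$ if and only if $y_e=1$;
\item the joint law of any $f/8$ vertices does not depend on $y$.
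\end{enumerate}
\end{lemma}
\begin{proof}
We first build a \emph{table}. Let the channels be the $M$ lines of the affine plane of order $f^2$ that have one of $\sigma$ fixed slopes. Each point lies on $\sigma$ channels, and two channels share at most one point. Split the $f^2$ points of each channel into $f$ \emph{segments} of size $f$. The table has five layers: entries, segments, points, a second copy of the segments, and exits. Its arcs form the paths
\[
\text{entry }e\ \to\ \Sigma\ \to\ p\ \to\ \text{second copy of }\Sigma\ \to\ \text{exit }e
\]
for every segment $\Sigma$ of $e$ and every point $p\in\Sigma$. The width is at most $f^4$ and the load is at most $Mf^2$.

To choose a setting, draw independently for each channel a subset $X_e$ of its points from $\mu_{y_e}$, using Lemma~\ref{lem:or} with $b=f/8$. Entries and exits are always on. A point is on if it lies in some $X_e$. Both copies of a segment of $e$ are on if the segment avoids $X_{e'}$ for every $e'\ne e$.

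Consider a live path from entry $e$ to exit $e'$ through a point $p$, and let $p\in X_{e''}$. The two segments on the path force $e''=e$ and $e''=e'$. So the table satisfies (a), and channel $e$ has a live path only if $X_e\neq\emptyset$. Conversely, fix a nonempty $X_e$ and a segment of $e$ that meets it. This segment is off with probability at most $f\sigma\cdot10/f^2\le1/(2\kappa)$. Hence channel $e$ has a live path with probability at least $1-1/(2\kappa)$ if $y_e=1$, and at most $1/4$ if $y_e=0$.

The state of any one vertex depends on at most one membership bit of each $X_e$. Indeed, a segment meets every other channel in at most one point, and it ignores the set of its own channel. Since the sets $X_e$ are independent, Lemma~\ref{lem:or}(i) gives (c) for the table.

Now connect $\kappa$ independent tables in series, identifying the exits of each with the entries of the next. Connect $\kappa$ independent such chains in parallel, identifying their first layers and their last layers. Properties (a) and (c) are preserved. If $y_e=1$, each chain has a live path for $e$ with probability at least $1/2$, so all chains fail with probability at most $2^{-\kappa}$. If $y_e=0$, some chain has one with probability at most $\kappa4^{-\kappa}\le2^{-\kappa}$.
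\end{proof}

An algorithm that spends $f/8$ queries on one bank might learn about many channels at once. To make this useless, we split each switch into shares and store them in different banks.

\begin{lemma}[Amplification]\label{lem:amp}
Suppose a network of depth $h$, width at most $N$ and load at most $fN$ is $(d,\gamma)$-opaque, where $f^3\le f^3d\le N$ and $2\kappa N^2<2^\kappa$. Put $N'=200\kappa^2fN$. Then there is a network of depth at most $5\kappa^2h$, width at most $N'$ and load at most $fN'$ that is $(df/8,\ \gamma+4\kappa Nh2^{-\kappa})$-opaque.
\end{lemma}
\begin{proof}
Replace each layer by a \emph{column} of $\kappa$ consecutive stages. Each stage consists of $B=\lceil4N/M\rceil$ banks side by side. Note that $4d\le B\le5N/M\le N$. Every vertex $v$ of the old layer is assigned to one bank in each stage, with at most $M/4$ vertices per bank. We choose the assignment so that
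\begin{equation}\label{eq:expand}
\text{for $t\le B/2$, any $t$ banks of the column include all $\kappa$ banks of at most $t$ vertices.}
\end{equation}
To see that this is possible, give each bank $M/4$ slots, and use an independent random injection into the slots for each stage. Given $t+1$ vertices and $t$ banks, the chance that these banks include all banks of these vertices is at most $2^{-\kappa(t+1)}$. So \eqref{eq:expand} fails with probability at most $\sum_{t\ge1}(\kappa B)^tN^{t+1}2^{-\kappa(t+1)}<1$.

In its bank at stage $j$, the vertex $v$ owns four channels $(v,j,c,c')$, where $c,c'\in\{0,1\}$. Join the exit of $(v,j,c,c')$ to the entry of $(v,j+1,c',c'')$ for all $c,c',c''$. Add a first layer with a vertex $v^-$ joined to the entries of $(v,1,0,c)$. Add a last layer with a vertex $v^+$ joined from the exits of $(v,\kappa,c,1)$. The vertices $v^\pm$ are always on. Each old arc $v\to u$ becomes $v^+\to u^-$. A column has depth $\kappa(4\kappa+1)+2\le5\kappa^2$ and width at most $B\kappa f^4\le N'$. The load is at most $5\kappa Nf^2\le fN'$.

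Draw an old setting $z$ from $\nu_0$ or $\nu_1$. Independently for each $v$, choose uniform shares $z_{v,1},\dots,z_{v,\kappa}\in\{0,1\}$ subject to their XOR being $z_v$. Give channel $(v,j,c,c')$ the bit $1$ exactly when $c\oplus c'=z_{v,j}$, and give unused channels the bit $0$. Set the banks independently by Lemma~\ref{lem:bank}. Except with probability $4\kappa Nh2^{-\kappa}$, every used channel behaves as in (b). In that case, within a column, $v^-$ has a live path to $u^+$ exactly when $u=v$ and $z_v=1$. So the value of $\PATH$ is preserved.

Finally, fix a set $S$ of fewer than $df/8$ new vertices. Call a bank \emph{heavy} if it contains at least $f/8$ of them, and call an old vertex \emph{exposed} if all its banks are heavy. There are fewer than $d$ heavy banks. By \eqref{eq:expand}, applied to each column, there are fewer than $d$ exposed vertices. By (c), the law of the setting on $S$, given all shares, depends only on the shares in heavy banks. For an unexposed $v$, these form a proper subset of its shares, so they are uniform and independent of $z$. Thus the law on $S$ is determined by the law of $z$ on the exposed vertices, which is the same under $\nu_0$ and $\nu_1$.
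\end{proof}

\begin{lemma}\label{lem:network}
Fix $\theta>0$. For every integer $s\ge1$ there is a network of width at most $s$, load at most $s^{1+\theta}$ and depth $(\log_2 2s)^{O(1)}$ with $Q(\PATH)=\Omega(s^{1-\theta})$.
\end{lemma}
\begin{proof}
For bounded $s$, a single vertex suffices. Otherwise let $J=\lceil4/\theta\rceil$, and let $f$ be the largest power of two with $f^{J+4}\le s$. A single vertex is $(1,0)$-opaque. Starting from it, with $N=f^3$, apply Lemma~\ref{lem:amp} $J$ times. After $j$ steps we have $N=f^3(200\kappa^2f)^j$ and $d=(f/8)^j$. The hypotheses hold at each step, and the total error is $o(1)$, because $2^\kappa$ exceeds every fixed power of $f$.

The final network has width at most $f^{J+4}\le s$, load at most $fs\le s^{1+\theta}$ and depth at most $(5\kappa^2)^J$. It is $(d,1/10)$-opaque with $d=\Omega(s^{J/(J+4)})$. An algorithm for $\PATH$ accepts with probability at least $0.6$ under $\nu_1$ and at most $0.4$ under $\nu_0$. By Lemma~\ref{lem:poly}, it makes at least $d/2$ queries.
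\end{proof}

\noindent\textbf{Comments.} Each round multiplies both the width and the complexity by about $f$. Replacing each switch by a parity of $f$ switches would do the same, but it would multiply the depth by $f$. Replacing it by an OR would keep the depth small, but would gain only $\sqrt f$. The bank achieves the larger gain at small depth because many channels share the points.

\subsection{Hiding the Switches}

We will represent a switch that is on by a two-edge path through an unknown middle vertex. Different switches must use different middle vertices. Their hiding places are therefore dependent, and Lemma~\ref{lem:adv} does not apply directly.

Let $I$ be partitioned into classes of size at most $\ell$. A \emph{placement} is a map $\pi:I\to[2\ell]$ that is injective on each class. Define $X(z,\pi)\in\{0,1\}^{I\times[2\ell]}$ by setting $X_{i,j}=1$ exactly when $z_i=1$ and $\pi(i)=j$.

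\begin{lemma}\label{lem:hide}
Let $F:\{0,1\}^I\to\{0,1\}$. An algorithm that computes $F(z)$ with bounded error from queries to $X(z,\pi)$, for all $z$ and $\pi$, makes $\Omega(\sqrt\ell\,Q(F))$ queries.
\end{lemma}
\begin{proof}
Reduce the error to $1/16$. Let $\Gamma$ attain $\Adv(F)$, and take real unit vectors $a,b$ with $a^\top\Gamma b=\|\Gamma\|$. Let $\Psi_z$ be the current state on input $X(z,\pi)$, viewed as a function of a uniform placement $\pi$. Inner products are averaged over $\pi$. We track
\[
\Phi=\sum_{z,z'}\Gamma_{z,z'}\,a_zb_{z'}\langle\Psi_z,\Psi_{z'}\rangle ,
\]
and use the inequality $|\sum A_{z,z'}\langle\xi_z,\xi'_{z'}\rangle|\le\|A\|(\sum\|\xi_z\|^2)^{1/2}(\sum\|\xi'_{z'}\|^2)^{1/2}$.

Initially $\Phi=\|\Gamma\|$. At the end, let $\Pi$ project onto acceptance. Then $\langle\Psi_z,\Psi_{z'}\rangle=\langle\Pi\Psi_z,\Psi_{z'}\rangle+\langle\Psi_z,(1-\Pi)\Psi_{z'}\rangle$, where $\Pi\Psi_z$ and $(1-\Pi)\Psi_{z'}$ have norm at most $1/4$. So $|\Phi|\le\|\Gamma\|/2$.

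Input-independent unitaries do not change $\Phi$. Let $R_i$ project onto queries in $\{i\}\times[2\ell]$, and let $P_i$ project onto the query $(i,\pi(i))$. A query changes $\Phi$ by
\[
-2\sum_i\sum_{z,z'}(\Gamma_i)_{z,z'}\,a_zb_{z'}\langle P_i\Psi_z,P_i\Psi_{z'}\rangle .
\]
If $z_i=0$, then $\Psi_z$ does not depend on $\pi(i)$. Given the rest of $\pi$, the value $\pi(i)$ is uniform on at least $\ell$ choices. Hence $\|P_i\Psi_z\|^2\le\|R_i\Psi_z\|^2/\ell$, and likewise for $z'$.

Put $\alpha_i=\sum_za_z^2\|R_i\Psi_z\|^2$ and $\beta_i=\sum_{z'}b_{z'}^2\|R_i\Psi_{z'}\|^2$. Each of these sequences sums to at most $1$. Split $\Gamma_i$ into the blocks $(z_i,z'_i)=(0,1)$ and $(1,0)$, each of norm at most $1$. The change in $\Phi$ is then at most $4\sum_i\sqrt{\alpha_i\beta_i/\ell}\le4/\sqrt\ell$ in absolute value. So there are at least $\sqrt\ell\,\|\Gamma\|/8$ queries, and Lemma~\ref{lem:adv} finishes the proof.
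\end{proof}

\subsection{Searching for a Zero Rectangle}\label{sec:rect}

Fix $0<\theta<1/10$, and put $k=\lceil3/\theta\rceil+2$ and $w=\lceil12k/\theta\rceil$. We first construct a slowly changing measure of how much of each set $A_u$ has been seen.

\begin{lemma}\label{lem:closure}
For all large $r$, the maps $a_1,\dots,a_w$ can be chosen so that there is a function $\beta:[0,1]^R\to[0,1]^U$ with these properties:
\begin{enumerate}[(i)]
\item $\beta(0)=0$;
\item $\beta_u(z)=1$ whenever $z$ equals $1$ on at least $k$ elements of $A_u$;
\item changing one coordinate of $z$ by $\delta$ moves $\beta(z)$ by at most $L|\delta|$ in Euclidean norm, where $L=2r^\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\tau=r^{1-\theta}$ and $A(Y)=\bigcup_{u\in Y}A_u$. We choose the maps so that
\begin{equation}\label{eq:exp2}
|A(Y)|\ge(w-k+2)|Y|\qquad\text{whenever }|Y|\le3\tau .
\end{equation}
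Uniformly random maps work. For $|Y|=y\le3\tau$, expose the $wy$ elements one at a time. Each repeats an earlier one with conditional probability at most $3r^{-\theta}$, and a violation needs at least $(k-2)y$ repeats. The total failure probability is at most
$\sum_{y\ge1}r^{2y}2^{wy}(3r^{-\theta})^{(k-2)y}\le\sum_{y\ge1}(2^w3^k/r)^y<1$.

For $\|z\|_1\le\tau$, $t\in[w-k,w-k+1]$ and $|Y|\le3\tau$, define
\[
\Phi_{z,t}(Y)=t|Y|-\sum_{\xi\in A(Y)}(1-z_\xi).
\]
By \eqref{eq:exp2}, $\Phi_{z,t}(Y)\le\|z\|_1-|Y|$. Since $\Phi_{z,t}(\emptyset)=0$, every maximizer has size at most $\|z\|_1\le\tau$. Suppose $z\le z'$ coordinatewise and $|Y|,|Y'|\le\tau$. Comparing the contribution of each $\xi$ gives
\[
\Phi_{z,t}(Y)+\Phi_{z',t}(Y')\le\Phi_{z,t}(Y\cap Y')+\Phi_{z',t}(Y\cup Y').
\]
So if $Y$ maximizes $\Phi_{z,t}$ and $Y'$ maximizes $\Phi_{z',t}$, then $Y\cup Y'$ maximizes $\Phi_{z',t}$. It follows that there is a unique largest maximizer $Y_t(z)$, and that it grows with $z$. Let $c_u(z)$ be the measure of the set of $t\in[w-k,w-k+1]$ for which $u\in Y_t(z)$.

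We have $c(0)=0$. If $z$ has $k$ ones on $A_u$, then adding $u$ to a maximizer changes $\Phi_{z,t}$ by at least $t-(w-k)\ge0$, so $c_u(z)=1$. The function $g_z(t)=\max_Y\Phi_{z,t}(Y)$ is piecewise linear, with slope $|Y_t(z)|$ wherever it is differentiable. Therefore
\[
\sum_uc_u(z)=g_z(w-k+1)-g_z(w-k).
\]
Raising one coordinate of $z$ by $\delta$ raises each $g_z(t)$ by an amount in $[0,\delta]$, and lowers no $c_u$. So it moves $c(z)$ by at most $\delta$ in $\ell_1$ norm.

Set $\beta_u(z)=\min\{1,c_u(z)+\|z\|_1/\tau\}$ if $\|z\|_1\le\tau$, and $\beta_u(z)=1$ if $\|z\|_1\ge\tau$. The two definitions agree when $\|z\|_1=\tau$. Parts (i) and (ii) are clear, and (iii) holds because $1+\sqrt{|U|}/\tau\le L$.
\end{proof}

\begin{lemma}\label{lem:rect}
With these maps, every nonempty $\cT\subseteq U\times U$ satisfies $Q(\RECT_\cT)=\Omega(r^{-3\theta}\sqrt{|\cT|})$.
\end{lemma}
\begin{proof}
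\emph{Weights.} For $S\subseteq R\times R$, let $S^\xi\in\{0,1\}^R$ be the indicator of its column $\xi$. For $t=(u,v)$, write $C_t=A_u\times A_v$ and define
\[
\alpha_t(S)=1-\beta_v\Big(\big(\beta_u(S^\xi)\big)_{\xi\in R}\Big).
\]
Then $\alpha_t(\emptyset)=1$. Adding a cell $e$ to $S$ changes one coordinate of one column. Applying Lemma~\ref{lem:closure}(iii) twice gives
\begin{equation}\label{eq:lip}
\sum_t\big(\alpha_t(S\cup\{e\})-\alpha_t(S)\big)^2\le L^4 .
\end{equation}
If $\alpha_t(S)\ne0$, then by (ii) fewer than $k$ columns of $C_t$ contain $k$ or more cells of $S\cap C_t$. Hence
\begin{equation}\label{eq:light}
\alpha_t(S)\ne0\quad\Longrightarrow\quad|S\cap C_t|\le2(k-1)w .
\end{equation}

\emph{Two norms.} Let each bit of $x$ be $0$ independently with probability $p=r^{-6/w^2}$. For a vector-valued function $\phi$ of $x$, put $\|\phi\|^2=\mathbb E\|\phi(x)\|^2$. Let $\|\phi\|_t^2$ be the same expectation, conditioned on $x$ being zero on $C_t$. Put $\chi(0)=\sqrt{(1-p)/p}$ and $\chi(1)=-\sqrt{p/(1-p)}$. The functions $\chi_S(x)=\prod_{e\in S}\chi(x_e)$ form an orthonormal basis, and we write $\phi=\sum_S\chi_S\hat\phi(S)$.

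Call $\phi$ \emph{$t$-light} if $\hat\phi(S)=0$ whenever $|S\cap C_t|>2kw$. For such $\phi$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:restrict}
\|\phi\|_t^2=\sum_{S:\,S\cap C_t=\emptyset}\ \Big\|\sum_{J\subseteq C_t,\ |J|\le2kw}\chi(0)^{|J|}\hat\phi(S\cup J)\Big\|^2\le\Lambda^2\|\phi\|^2,
\end{equation}
where $\Lambda^2=2^{w^2}p^{-2kw}=O(r^\theta)$.

\emph{One query.} Take a $T$-query algorithm with error at most $r^{-2}$. Let $\psi_j(x)$ be its state just before query $j+1$, and let $\psi_T(x)$ be its final state. Let $O$ be the query operator. Let $\cA_t$ multiply the coefficient of $\chi_S$ by $\alpha_t(S)$. This operator commutes with every input-independent operator, and it fixes $\psi_0$. Put
\[
\delta_{t,j}=(O\cA_t-\cA_tO)\psi_j .
\]
When the query register holds $e$, the operator $O$ acts as a $2\times2$ unitary on each pair $\chi_S,\chi_{S\cup\{e\}}$ with $e\notin S$. So $\delta_{t,j}$ is $t$-light by \eqref{eq:light}. On such a pair the commutator has norm at most $|\alpha_t(S\cup\{e\})-\alpha_t(S)|$, and on the null query it vanishes. These components are orthogonal, so \eqref{eq:lip} gives $\sum_t\|\delta_{t,j}\|^2\le L^4$.

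\emph{All queries.} If $W$ is the unitary that follows query $j+1$, then
\[
\psi_{j+1}-\cA_t\psi_{j+1}=WO(\psi_j-\cA_t\psi_j)+W\delta_{t,j}.
\]
Both $W$ and $O$ are unitary for each fixed $x$, so they preserve $\|\cdot\|_t$. With \eqref{eq:restrict}, this gives $\|\psi_T-\cA_t\psi_T\|_t\le\Lambda\sum_{j<T}\|\delta_{t,j}\|$.

Let $\phi$ be the projection of $\psi_T$ onto output $0$. A random $x$ has a zero rectangle with probability at most $r^4p^{w^2}=r^{-2}$, so $\|\phi\|^2\le2r^{-2}$. On the other hand, $\|\phi\|_t\ge1/2$ for $t\in\cT$. Since $\cA_t\phi$ is $t$-light and has norm at most $\|\phi\|$,
\[
\tfrac12\le\|\cA_t\phi\|_t+\|\psi_T-\cA_t\psi_T\|_t\le\Lambda\|\phi\|+\Lambda\sum_{j<T}\|\delta_{t,j}\| .
\]
Averaging over $t\in\cT$ gives $1/2\le o(1)+T\Lambda L^2/\sqrt{|\cT|}$. Thus $T=\Omega(r^{-5\theta/2}\sqrt{|\cT|})$. Reducing the error to $r^{-2}$ costs only a factor $O(\log r)$, and the lemma follows.
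\end{proof}

\subsection{The $n^{7/4}$ Bound}

We can now assemble the graph.

\begin{theorem}\label{thm:main}
Fix $\varepsilon>0$. For all large $n$ and all $m$ with $2n\le m\le\binom n2$, there are an undirected host graph with $n$ vertices and at most $m$ edges, and an integer $\Delta=(\log n)^{O(1)}$, such that deciding whether a spanning subgraph has diameter at most $\Delta$ requires
\[
\Omega\big(n^{-\varepsilon}\min\{m,\;n^{3/4}\sqrt m\}\big)
\]
quantum queries. The same holds if present edges have weight $1$ and absent edges are kept with weight $2$. In particular, the bound holds in the weighted adjacency list model, and unweighted graphs require $\Omega(n^{7/4-\varepsilon})$ adjacency matrix queries.
\end{theorem}
\begin{proof}
\emph{Parameters.} Let $\theta=\min\{\varepsilon,1\}/20$, let $w$ be as in Section~\ref{sec:rect}, and let $D=\lceil w^2/\theta\rceil$. Let $r=b^D$ be the largest $D$th power not exceeding $n^{1/2-\theta}$. Put
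\[
s=\lfloor\min\{\sqrt n,m/n\}\rfloor,\qquad\ell=\lfloor m/(ns)\rfloor .
\]
Then $1\le s,\ell\le\sqrt n$, $s\ell\le m/n$, and $ns\sqrt\ell=\Omega(\min\{m,n^{3/4}\sqrt m\})$.

Identify $[r]$ with $\{0,\dots,b-1\}^D$, and call its elements \emph{hubs}. Take the maps $a_i$ from Lemma~\ref{lem:closure}. Each of the $w^2$ numbers $\|a_i(u)-a_j(v)\|^2$ takes at most $Db^2$ values. By the pigeonhole principle, there are numbers $\rho_{ij}$ for which
\[
\cT=\{(u,v):\ \|a_i(u)-a_j(v)\|^2=\rho_{ij}\text{ for all }i,j\in[w]\}
\]
has size at least $r^4(Db^2)^{-w^2}=\Omega(r^{4-2\theta})$. Call a cell $((i,a),(j,a'))$ \emph{active} if $\|a-a'\|^2=\rho_{ij}$. Then $(u,v)\in\cT$ exactly when all cells of $A_u\times A_v$ are active, so $\RECT_\cT$ depends only on active cells.

Give each active cell its own copy of the network of Lemma~\ref{lem:network}, whose depth we call $h$. Let $F=\RECT_\cT\circ\PATH$. Lemmas~\ref{lem:adv}, \ref{lem:network} and \ref{lem:rect} give
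\[
Q(F)=\Omega(r^{2-4\theta}s^{1-\theta})=\Omega(n^{1-5\theta}s).
\]
Split each layer of each copy into at most $\lceil s/\ell\rceil$ classes of size at most $\ell$. By Lemma~\ref{lem:hide}, computing $F(z)$ from $X=X(z,\pi)$ takes $\Omega(n^{1-5\theta}s\sqrt\ell)$ queries, which is at least the claimed bound. It remains to build a graph in which each host edge is either always present or given by one bit of $X$, and whose diameter determines $F(z)$.

\emph{Gadgets.} Turn each copy of the network into an undirected gadget with layers $0,\dots,H$, where $H=3h+1$. Each network layer becomes three layers. The first contains a vertex $v^{\rm in}$ for each network vertex $v$. The second contains $2\ell$ middle vertices for each class. The third contains a vertex $v^{\rm out}$ for each $v$. The $j$th middle vertex of the class of $v$ is adjacent to $v^{\rm in}$ and to $v^{\rm out}$ exactly when $X_{v,j}=1$. Each arc $v\to v'$ becomes an edge from $v^{\rm out}$ to $v'^{\,\rm in}$. Layer $0$ is a source, joined to all in-vertices of the first network layer. Layer $H$ is a sink, joined to all out-vertices of the last one.

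Since $\pi$ is injective on classes, each middle vertex serves at most one $v$. Hence the gadget has a monotone path from source to sink exactly when $\PATH=1$ for its copy. Each layer has at most $W=2(s+\ell)$ vertices. Number them, giving the source and the sink the number $1$.

\emph{Sheets.} For each $(i,j)\in[w]^2$, create a \emph{sheet} with layers $0,\dots,H$. Each layer has one \emph{node} for each point of $\{0,\dots,H(b-1)\}^D$, and each node consists of $W$ numbered vertices. The source of a hub $a$ is vertex $1$ of node $Ha$ in layer $0$. Its sink is vertex $1$ of node $Ha$ in layer $H$. For each active cell $((i,a),(j,a'))$, place layer $\lambda$ of its gadget in the node
\[
(H-\lambda)a+\lambda a'
\]
of layer $\lambda$, respecting the numbering. We call this sequence of nodes the \emph{route} of the cell. Two consecutive nodes of a route determine $a'-a$, and then $a$. So different gadgets share no host edges.

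Let $((i,a),(j,a'))$ be active, and consider a monotone path of gadget edges from the source of $a$ to the sink of $a'$. Its $H$ steps between nodes all have Euclidean length $\sqrt{\rho_{ij}}$, and they sum to $H(a'-a)$, which has length $H\sqrt{\rho_{ij}}$. Therefore every step equals $a'-a$. The path follows the route of this cell and uses only its gadget.

Next attach to the source of each hub $a$ a private monotone path that ends in layer $H-1$. Join its last vertex to the sink of every $a'$ for which $((i,a),(j,a'))$ is inactive. Now a monotone path from the source of $a$ to the sink of $a'$ exists exactly when the cell is inactive or its network has $\PATH=1$.

\emph{The whole graph.} Put $\Delta=H+4$, and use levels $0,\dots,\Delta$. The sheets occupy levels $2,\dots,\Delta-2$. Level $1$ is a copy of $U$, in which $u$ is joined to the source of $a_i(u)$ in every sheet $(i,j)$. Level $\Delta-1$ is another copy of $U$, in which $v$ is joined to the sink of $a_j(v)$ in every sheet $(i,j)$. Each such $u$ has a pendant neighbor $u^*$ in level $0$, and each such $v$ has a pendant neighbor $v^*$ in level $\Delta$. There is a monotone path from $u^*$ to $v^*$ exactly when $(u,v)\notin\cT$ or some cell of $A_u\times A_v$ has $\PATH=1$. So all these paths exist if and only if $F(z)=1$.

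So far there are $\tilde O(r^2+rW)=o(n)$ vertices and $\tilde O(r^2s^{1+\theta}\ell)=o(m)$ host edges. Add a path $c_1,\dots,c_{\Delta-1}$, with $c_\lambda$ in level $\lambda$. Add new vertices to level $2$ until there are $n$ vertices in all, and join each $c_\lambda$ to all other vertices of its level. This adds at most $n$ edges, so the host has at most $m$ edges.

The added path puts two vertices within distance $\Delta$ if their levels differ by at most $\Delta-2$, or if one of them is some $c_\lambda$. Every remaining pair consists of one of $u,u^*$ and one of $v,v^*$. Hence the diameter is at most $\Delta$ when $F(z)=1$. Conversely, a path of length at most $\Delta$ from $u^*$ to $v^*$ must be monotone, so it avoids the $c_\lambda$. It also cannot use an edge of weight $2$. Hence the diameter exceeds $\Delta$ when $F(z)=0$, in both versions of the problem.

In the weighted version the adjacency lists are public, and a list query reveals only one weight. So a list query, like a matrix query, can be simulated with $O(1)$ queries to $X$.
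\end{proof}

\section{A Matching Algorithm}

We use two known results.

\begin{lemma}[\citealp{LL}]\label{lem:tree}
Suppose a deterministic decision tree has depth at most $K$ and receives at most $g\ge1$ answers equal to $1$ on every input. Then the leaf it reaches can be found with bounded error using $O(\sqrt{Kg})$ quantum queries.
\end{lemma}

\begin{lemma}[Variable-time search; \citealp{Ambainis,AKV}]\label{lem:vts}
Let $y_1,\dots,y_n$ be bits with unknown costs $t_1,\dots,t_n\ge1$, and let $T\ge\sum_ut_u^2$ be known. Suppose that a bounded-error procedure, given $u$ and $t$, makes $O(t)$ queries and outputs $y_u$ if $t\ge t_u$ and ``unfinished'' otherwise. Then $\bigvee_uy_u$ can be computed with $\tilde O(\sqrt T)$ queries.
\end{lemma}

\begin{theorem}\label{thm:upper}
For every directed or undirected host with $n$ vertices and $m\ge n$ edges, the diameter of a spanning subgraph can be computed with $\tilde O(\min\{m,n^{3/4}\sqrt m\})$ quantum queries.
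\end{theorem}
\begin{proof}
Reading every edge takes $m$ queries. For the other bound, fix a deterministic breadth-first search that probes a host edge only when it leads from the current vertex to an undiscovered one. Each positive answer discovers a vertex. Let $P_u$ be the set of edges probed when the search starts at $u$.

Sample $k=\lceil\sqrt n\rceil$ hubs independently and uniformly. Running the searches from all hubs, without repeating a probe, is a decision tree of depth at most $m$ with at most $kn$ positive answers. By Lemma~\ref{lem:tree}, we learn all its answers with $O(\sqrt{mkn})$ queries.

Let $K_u$ be the number of edges of $P_u$ that no hub has probed. Take $u$ uniformly at random and fix an edge. By symmetry, the chance that $u$ is the only one of the $k+1$ samples to probe it is at most $1/(k+1)$. By Markov's inequality, $\sum_uK_u\le10nm/k$ with probability at least $9/10$.

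Put $t_u=\sqrt{n(K_u+1)}$. Given $u$ and $t$, run the search from $u$ using the stored answers, and report ``unfinished'' if it needs more than $t^2/n-1$ new probes. By Lemma~\ref{lem:tree}, this costs $O(t)$ quantum queries, and it finds the eccentricity of $u$ exactly when $t\ge t_u$. Lemma~\ref{lem:vts} therefore decides whether some eccentricity exceeds a given threshold with $\tilde O(n+n\sqrt{m/k})$ queries. Binary search over the threshold gives the diameter. Both stages cost $\tilde O(n^{3/4}\sqrt m)$.
\end{proof}

\noindent\textbf{Comments.} This algorithm probes specified host edges, which an unsorted adjacency list does not allow at unit cost. So for lists our lower bound is known to be tight only for $m\le n^{3/2}$, where it matches the cost of reading the input.

\section{Conclusion}

The quantum query complexity of the diameter of an unweighted graph is $n^{7/4\pm o(1)}$ in the adjacency matrix model. For weighted adjacency lists it is $m^{1-o(1)}$ when $m\le n^{3/2}$, and at least $n^{3/4-o(1)}\sqrt m$ for larger $m$. Thus the diameter is polynomially harder than single-source shortest paths, which answers the question of \citet{WB} for this parameter. We have not determined the exact exponent for denser adjacency lists, the corresponding lower bound for the radius, or the optimal quantum running time.

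\end{document}
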